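\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=$(\arabic*)$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\qgr}{qgr}
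\DeclareMathOperator{\module}{mod}
\DeclareMathOperator{\umcm}{\underline{mcm}}

\begin{document}

\title{Rationality of noncommutative del Pezzo surfaces and quadric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Artin's conjecture on the birational classification of noncommutative surfaces for noncommutative del Pezzo surfaces with a full exceptional collection: the function field of such a surface is the function field of a quantum plane. The surfaces are defined by Serre duality, ampleness and two conditions on the Euler form. No point module and no anticanonical curve is assumed to exist. The theorem applies to every noncommutative quadric surface $A/(z)$ that is a graded isolated singularity. We show that $A/(z)$ is prime and rational. It is either a domain, or its derived category is glued from that of a quantum plane and four or seven exceptional objects, according to the Clifford deformation $C_{A^!}(z)$.
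\end{abstract}

\maketitle

\section*{Introduction}

We fix an algebraically closed field $\kk$ of characteristic zero. Algebras, categories and functors are $\kk$-linear.

A central open problem of noncommutative projective geometry is Artin's conjecture \cite{Ar}. It predicts that the function field of a noncommutative surface is finite over its center, is ruled over a curve, or is the function field of a quantum plane. The classification results that are available start from some commutative geometry inside the surface. This may be a large center \cite{CI}, a commutative function field \cite{RS}, a suitable family of curves \cite{CN}, or an anticanonical curve \cite{Ra}. For a surface given only by homological data it is not even known how to find a point.

Noncommutative quadrics are surfaces of this last kind. Let $A$ be a noetherian Koszul Artin-Schelter regular algebra, let $z\in A_2$ be regular and central, and put $S=A/(z)$. The stable category $\umcm S$ is governed by the Clifford deformation $C_{A^!}(z)$, and $S$ is a noncommutative graded isolated singularity exactly when $C_{A^!}(z)_0$ is semisimple \cite{SV,HY,MU}. For $A$ of dimension three there are complete classifications \cite{HMM,CLW}. Liu, Shen and Wang \cite{LSW} proposed to treat dimension four, and to that end they computed $\umcm S$ when $A$ is a double Ore extension. Beyond $\umcm S$, the geometry of such surfaces has mostly been studied when $z$ is irreducible \cite{SV,MUW}. In particular, Mori and Nyman \cite{MN} identified the standard smooth quadrics with the quadrics of Van den Bergh \cite{VdB}.

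We study both questions through one class of surfaces. A \emph{noncommutative del Pezzo surface} is a noetherian category $\X$ with a Serre functor $\omega[2]$ such that $\omega^{-1}$ is ample, and whose Euler form has the shape that the Riemann-Roch and Hodge index theorems give in the commutative case (Definition \ref{def: dP}). Let $\X_1\subseteq\X$ consist of the objects of dimension at most one.

\begin{theorem}\label{main1} {\rm (Theorem \ref{thm: rational})}
Let $\X$ be a noncommutative del Pezzo surface such that $D^b(\X)$ has a full exceptional collection. Then $\X/\X_1\cong\module D$, where $D$ is the function field of a quantum plane.
\end{theorem}

So Artin's conjecture holds for these surfaces. The theorem covers every noetherian $3$-preprojective algebra whose degree zero part has an acyclic quiver and the Euler form of a commutative del Pezzo surface, with no genericity assumption on the relations (Example \ref{ex: preprojective}). Algebras of this kind serve as a definition of noncommutative cubic surfaces in \cite{AOU}. The theorem also covers Euler forms that belong to no commutative del Pezzo surface, and one of these occurs for quadrics.

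\begin{theorem}\label{main2} {\rm (Theorem \ref{thm: quadric})}
Let $A$ be a noetherian Koszul Artin-Schelter regular algebra with Hilbert series $(1-t)^{-4}$, and let $z\in A_2$ be regular and central. Suppose that $S=A/(z)$ is a noncommutative graded isolated singularity. Then $S$ is prime, and there is a quantum plane $B$, with function field $D$, for which one row of the following table holds.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
C_{A^!}(z)_0 & Q(S)_0 & D^b(\qgr S)\\ \hline
M_2(\kk)\times M_2(\kk) & D & \langle L_1,L_2,L_3,L_4\rangle\\
M_2(\kk)\times \kk^{4} & M_2(D) & \langle D^b(\qgr B),Z_1,\dots,Z_4\rangle\\
\kk^{8} & M_2(D) & \langle D^b(\qgr B),Z_1,\dots,Z_7\rangle
\end{array}
\]
Here $Q(S)$ is the graded quotient ring, the $L_i$ are exceptional objects of rank one, and the $Z_j$ are mutually orthogonal exceptional objects of rank zero.
\end{theorem}

The proof of Theorem \ref{main1} is a minimal model program for exceptional collections. The main step is a noncommutative version of the theorem of Kuleshov and Orlov \cite{KO} that exceptional objects on a del Pezzo surface are shifted sheaves (compare also \cite{OU}). We use their spectral sequence and Mukai's lemma. Their argument also needs an anticanonical curve, and we replace it by an identity for rigid objects (Lemma \ref{lem: rigid}). The numerical step adapts the toric systems and the rank reduction of Hille--Perling \cite{HP}, Perling \cite{Pe} and Kuznetsov \cite{Ku}. Our conditions on the Euler form are modelled on \cite{dTV,Ku}. The last step recognizes the function field of a quantum plane from two small subspaces.

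We do not prove Artin's conjecture in general. Our numerical conditions exclude many orbifold surfaces, and we do not list the algebras $A/(z)$ up to isomorphism.

Section 1 collects definitions and numerical facts. Section 2 gives two criteria for a division algebra to be the function field of a quantum plane. Section 3 describes exceptional objects. Theorems \ref{main1} and \ref{main2} are proved in Sections 4 and 5.

\section{Preliminaries}

For a right noetherian graded algebra $B$, let $\qgr B$ be the category of finitely generated graded right modules modulo finite dimensional ones, and let $\OO(n)$ be the image of $B(n)$. We write $\hom$ and $\ext^i$ for the dimensions of $\Hom$ and $\Ext^i$.

A \emph{quantum plane} is a Koszul Artin-Schelter regular algebra $B$ with Hilbert series $(1-t)^{-3}$. It is a noetherian domain \cite{ATV1,ATV2}, and its \emph{function field} is the division algebra $Q(B)_0$. Let $x$ be a column whose entries form a basis of $B_1$. There is a $3\times3$ matrix $M$ over $B_1$ such that the entries of $Mx$, and also those of $x^TM$, form a basis of the space of relations. The collection $(\OO,\OO(1),\OO(2))$ is full, strong and exceptional in $D^b(\qgr B)$.

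\begin{theorem}[\cite{BP}; see also {\cite[Section 3]{VdB}}]\label{thm: BP}
Let $W_0$, $W_1$ and $N\subseteq W_0\otimes W_1$ be three-dimensional vector spaces. Suppose that $N$ contains no tensor of rank one, and that contraction with any nonzero functional on $W_0$ or on $W_1$ has rank at least two on $N$. Then there are a quantum plane $B$ and isomorphisms $\phi_i:B_1\to W_i$ such that $\phi_0\otimes\phi_1$ maps the relations of $B$ onto $N$.
\end{theorem}

Write $\chi=\sum_i(-1)^i\ext^i$ for the Euler form, and put $\langle x,y\rangle=\chi(x,y)-\chi(y,x)$.

\begin{definition}\label{def: dP}
A \emph{noncommutative del Pezzo surface} is an Ext-finite noetherian abelian category $\X$, with an autoequivalence $\omega$ and an object $\OO$, satisfying the following conditions.
\begin{enumerate}
\item $\omega[2]$ is a Serre functor of $D^b(\X)$.
\item Every object $M$ is a quotient of a finite sum of objects $\omega^n\OO$ with $n>0$, and $\Ext^i(\OO,\omega^{-n}M)=0$ for $i>0$ and $n\gg0$. Moreover, $\hom(\OO,\omega^{-n}\OO)$ is a polynomial of degree two in $n$ for $n\gg0$.
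\item On the numerical Grothendieck group, $\langle-,-\rangle$ has rank two and the quadratic form $\chi(x,x)$ has exactly two negative squares.
\end{enumerate}
\end{definition}

By \cite[Theorem 4.5]{AZ}, condition (2) implies that
\[
\Gamma=\bigoplus_{n\geq0}\Hom(\OO,\omega^{-n}\OO)
\]
is right noetherian and that $\X\cong\qgr\Gamma$. In particular, $\Gamma$ is a finitely generated algebra.

We use the following facts from \cite{Bo}. An exceptional pair $(E,F)$ can be mutated to exceptional pairs $(F',E)$ and $(F,E')$ that generate the same subcategory. Their classes are
\[
[F']=\pm([F]-\chi(E,F)[E]),\qquad [E']=\pm([E]-\chi(E,F)[F]).
\]
Let $(E_1,\dots,E_n)$ be an exceptional collection, and let $s$ be the operator on the lattice that it spans defined by $\chi(y,x)=\chi(x,sy)$. Mutating $E_1$ past all the other objects gives an object of class $\pm s^{-1}[E_1]$. We call this \emph{rotation}. If the collection is full, the new object is a shift of $\omega^{-1}E_1$. If the collection is strong, then the subcategory that it generates is equivalent to the homotopy category of bounded complexes of finite sums of the $E_i$.

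From now until the end of Section 4, $\X$ is a noncommutative del Pezzo surface with a full exceptional collection. Then $K=K_0(\X)$ is free of finite rank and $\chi$ is unimodular. Put $h(x)=\chi(\OO,x)$.

\begin{lemma}\label{lem: numerics}
There are $p\in K$, a homomorphism $d:K\to\Q$ and a rational number $c>0$ with the following properties. We call $r=\chi(-,p)$ the \emph{rank}.
\begin{enumerate}
\item $r=\chi(p,-)$, $r(p)=0$, $r(K)=\Z$, and $\langle x,y\rangle=r(x)d(y)-r(y)d(x)$.
\item $r(\omega x)=r(x)$ and $d(\omega x)=d(x)-c\,r(x)$. If $r(x)=0$, then $\omega x=x-d(x)p$.
\item $r(\OO)>0$, and $(r(M),d(M),h(M))$ is lexicographically positive for $0\neq M\in\X$.
\item $-\chi$ is symmetric on $\Ker r$. It induces a nondegenerate form on $\Ker r/\Z p$ with exactly one positive square.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=\omega^{-1}-1$. Serre duality gives $\langle x,y\rangle=\chi(x,(1-\omega)y)$, so $u$ has rank two. Since $h(\omega^{-n}\OO)$ is eventually quadratic, $u$ has a nilpotent Jordan block of size at least three. Hence $u^3=0$ and $u^2$ has rank one. Let $p$ be a primitive vector in $\im u^2\otimes\Q$. Then $\omega p=p$, so $r=\chi(p,-)$, and $r$ is onto by unimodularity. As $\omega$ is an isometry, $\Ker r=\Ker u^2$. Both $r$ and $\langle-,-\rangle$ factor through $K/\Ker u$, which has rank two. This proves (1).

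If $r(x)=0$, then $ux\in\Ker u\cap\im u\subseteq\Q p$, and (1) gives $ux=d(x)p$. Write $u^2x=c\,r(x)p$ for $x\in K$. Then $d(ux)=c\,r(x)$, and (2) follows.

For $M\neq0$ the polynomial
\[
h(\omega^{-n}M)=h(M)+n\,h(uM)+\binom n2c\,r(\OO)r(M)
\]
is eventually positive, and for $M=\OO$ it has degree two. Choose the sign of $p$ so that $r(\OO)>0$. Then $c>0$ and $r(M)\geq0$. If $r(M)=0$, then $h(uM)=r(\OO)d(M)$. This proves (3).

Finally, $p$ is isotropic, and $\Ker r$ is its orthogonal both for $\chi$ and for the symmetrization of $\chi$. So (4) follows from Definition \ref{def: dP}(3).
\end{proof}

A nonzero object has \emph{dimension} two if $r>0$, one if $r=0<d$, and zero otherwise. Let $\X_i$ be the Serre subcategory of objects of dimension at most $i$. Fix an injective homomorphism $\theta:K\to\R$. An object of dimension two, one or zero has \emph{slope} $d/r$, $h/d$ or $\theta/h$ respectively. Its \emph{phase} is the pair consisting of its dimension and its slope. Phases of smaller dimension are declared greater, and phases of equal dimension are ordered by slope.

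An object is \emph{semistable} if no nonzero subobject has greater phase. As $\X$ is noetherian, the usual argument (see \cite{Ru}) gives every $M$ a functorial Harder-Narasimhan filtration with semistable factors $M_\varphi$. By Lemma \ref{lem: numerics}, $\omega$ preserves semistability, strictly lowers phases of positive dimension, and fixes phases of dimension zero. So, if $M$ and $N$ are semistable of phases $\varphi<\psi$, then
\begin{equation}\label{eq: phases}
\Hom(N,M)=0,\qquad \Ext^2(M,N)=\Hom(N,\omega M)^*=0,\qquad \langle M,N\rangle\geq0.
\end{equation}

\section{Two Classes of Division Algebras}

Let $D$ be a division algebra. Every element of $D\setminus\kk$ is transcendental over $\kk$. A subset \emph{generates} $D$ if it lies in no proper division subalgebra. We call $D$ \emph{small} if it has finite left dimension over $\kk(t)$ for some $t\in D$. In that case $D^{\rm op}$ embeds in a matrix algebra over $\kk(t)$, so $D$ is finite over its center by Kaplansky's theorem. By Tsen's theorem, $D$ is then $\kk$ or the function field of a curve.

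\subsection{Division algebras generated by two subspaces}

\begin{proposition}\label{prop: plane}
Let $D$ be a division algebra that is not small. Suppose that $D$ is generated by two three-dimensional subspaces $W_0,W_1$, each containing $1$, with $\dim W_0W_1\leq6$. Then there is a quantum plane $B$ with $D\cong Q(B)_0$. Moreover, the product $W_0\otimes W_1\to W_0W_1$ is isomorphic to the product $B_1\otimes B_1\to B_2$.
\end{proposition}

\begin{proof}
\emph{Step 1: construction of $B$.} Choose a three-dimensional subspace $N$ of the kernel of $W_0\otimes W_1\to D$. It contains no tensor of rank one. Suppose that contraction with some nonzero $\xi\in W_0^*$ has rank at most one on $N$. Write $\Ker\xi=a(\kk+\kk t)$. The relations in $\Ker\xi\otimes W_1$ correspond to the elements of $Y=W_1\cap t^{-1}W_1$. So $\dim Y\geq2$, and equality holds because $t$ is transcendental. The planes $Y$ and $tY$ in $W_1$ meet, so $W_1=(\kk+\kk t+\kk t^2)y$ for some $y$. Since $1\in W_1$, we get $W_1\subseteq\kk(t)$.

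Some element of $N$ lies outside $\Ker\xi\otimes W_1$, and it shows that $W_0\subseteq a\kk(t)$. Since $1\in W_0$, we get $D=\kk(t)$, a contradiction. The same argument applies to functionals on $W_1$. So Theorem \ref{thm: BP} provides $B$, $\phi_0$ and $\phi_1$. Let $M$ and $x$ be as in Section 1.

\emph{Step 2: for each nonzero linear map $\phi:B_1\to D$, the matrix $\phi(M)$ has rank at least two.} This holds for $\kk$-valued maps by Step 1, and so for maps into any field by the Nullstellensatz. If $\phi$ is not injective, then its image lies in some $a(\kk+\kk t)$, and $a^{-1}\phi$ takes values in a field. Suppose that $\phi$ is injective and $\phi(M)=(a_ib_j)$. The rows of $M$ are linearly independent over $\kk$, so the $a_i$ are too, and likewise the $b_j$. Multiplication then gives a bilinear map $\kk^3\times\kk^3\to\phi(B_1)\cong\kk^3$ without zero divisors. This is impossible over an algebraically closed field.

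\emph{Step 3: continuation.} Suppose that $\phi_{n-1}$ and $\phi_n$ are nonzero and that their product kills the relations of $B$. Then $\phi_{n-1}(x)^T\phi_n(M)=0$, so $\phi_n(M)$ has rank exactly two. Define $\phi_{n+1}\neq0$ by $\phi_n(M)\phi_{n+1}(x)=0$, scaled on the right so that $W_{n+1}=\phi_{n+1}(B_1)$ contains $1$. The product of $\phi_n$ and $\phi_{n+1}$ again kills the relations, so this defines $\phi_n$ for all $n\geq0$.

The vector $\phi_{n+1}(x)$ spans the right kernel of $\phi_n(M)$, and $\phi_n(x)^T$ spans the left kernel of $\phi_{n+1}(M)$. As both $W_n$ and $W_{n+1}$ contain $1$, they generate the same division algebra. Hence every $W_n$ generates $D$.

\emph{Step 4: injectivity.} Make $\bigoplus_{n\geq0}D$ a graded right $B$-module by letting $b\in B_1$ act on degree $n$ as right multiplication by $\phi_n(b)$. Let $Y^m$ be the submodule generated by the element $1$ in degree $m$. Then $Y^m_n=W_m\cdots W_{n-1}$ and $Y^{m+1}\subseteq Y^m$. We claim that the surjection $\phi:B\to Y^0$ is injective.

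If it is not, then every $Y^m$ has a Hilbert polynomial of degree at most one, because $B$ is a domain. The coefficients of $n$ form a nonincreasing sequence of nonnegative integers. So there are $m$ and $C$ with $\dim Y^m_n/Y^{m+1}_n\leq C$ for all $n$. Take $t\in W_m\setminus\kk$ and put $Y=Y_n^{m+1}$. Then $\dim(Y+tY)\leq\dim Y+C$, whence
\[
\dim(Y+tY+\dots+t^jY)\leq\dim Y+jC\qquad\text{for all } j.
\]
So $\kk(t)Y^{m+1}_n$ has left dimension at most $C$ over $\kk(t)$. These spaces increase with $n$, and so they stabilize at some $Z\ni1$. For large $n$ we have $ZW_n\subseteq Z$. The elements $w$ with $Zw\subseteq Z$ form a division algebra, so $Z=D$. Thus $D$ is small, a contradiction.

The rule $ab^{-1}\mapsto\phi(a)\phi(b)^{-1}$, for $a,b\in B_n$ with $b\ne0$, now defines a homomorphism $Q(B)_0\to D$. Its image contains $W_0$, so it is an isomorphism. The last assertion is the injectivity of $\phi$ in degree two.
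\end{proof}

\subsection{Division algebras generated by a bimodule}

The next result is a form of the projection of a quadric from a point. For Sklyanin algebras this projection was constructed by Presotto and Van den Bergh \cite{PV}.

\begin{proposition}\label{prop: ruled}
Let $D$ be a division algebra that is not small, and let $t,t'\in D\setminus\kk$. Let $\cB\subseteq D$ be a nonzero $(\kk(t'),\kk(t))$-subbimodule of dimension at most two on each side. Suppose that $t$, $a^{-1}t'a$ and $a^{-1}\cB$ generate $D$ for every nonzero $a\in\cB$. Then $D$ is the function field of a quantum plane.
\end{proposition}

\begin{proof}
After replacing $t'$ by $a^{-1}t'a$ and $\cB$ by $a^{-1}\cB$, we may assume that $1$ lies in a simple subbimodule of $\cB$.

Suppose first that $\cB$ is not simple. Then this subbimodule has dimension one on each side, so $\kk(t')=\kk(t)$. Call this field $F$, and write $\cB=F\oplus Fw=F\oplus wF$. Then $wf=\sigma(f)w+\delta(f)$ for an automorphism $\sigma$ and a $\sigma$-derivation $\delta$ of $F$. If $\sigma\neq1$, then $\delta$ is inner, and after changing $w$ and $t$ we have $wt=qtw$ or $wt=(t+1)w$. If $\sigma=1$, we can rescale $w$ so that $wt-tw\in\kk$. In every case Proposition \ref{prop: plane} applies to $W_0=W_1=\kk+\kk t+\kk w$.

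Suppose now that $\cB$ is simple. Then it is identified with a field $F$ that is a quotient of the commutative ring $\kk(t')\otimes\kk(t)$. Both dimensions of $\cB$ are two, since otherwise $D$ would be $\kk(t)$ or $\kk(t')$. So $F$ is the function field of an integral curve $E\subseteq\PP^1\times\PP^1$ of bidegree $(2,2)$, which has arithmetic genus one. Let $\Delta$ and $\Delta'$ be the Cartier divisors $t=\infty$ and $t'=\infty$ on $E$, and let $e$ be a smooth point. Consider the three-dimensional subspaces
\[
W_0=H^0(E,\OO_E(\Delta'+e))\ni1,t',\qquad W_1=H^0(E,\OO_E(\Delta+e))\ni1,t
\]
of $F=\cB\subseteq D$. The products $(\kk+\kk t')W_1$ and $W_0(\kk+\kk t)$ are the same in $D$ as in $F$. So they lie in the five-dimensional space $H^0(E,\OO_E(\Delta+\Delta'+e))$. They account for a hyperplane of $W_0\otimes W_1$, so $\dim W_0W_1\leq6$ in $D$. Again Proposition \ref{prop: plane} applies.
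\end{proof}

\section{Exceptional Objects}

For $M,N\in\X$ put
\[
\beta(M,N)=\hom(M,N)-\ext^2(N,M)=\hom(M,N)-\hom(M,\omega N).
\]
On a commutative del Pezzo surface one bounds $\beta$ from below by means of a section of $\omega^{-1}$. We compute it instead. An object $H\in\X$ is \emph{rigid} if $\Ext^1(H,H)=0$.

\begin{lemma}\label{lem: rigid}
Let $H$ be rigid, and let $M$ and $N$ be direct summands of $H$. Then every $H_\varphi$ is rigid, and
\[
\beta(M,N)=\sum_\varphi\beta(M_\varphi,N_\varphi)+\sum_{\varphi<\psi}\langle M_\varphi,N_\psi\rangle.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the greatest phase that occurs in $H$. Put $M'=M_\psi$ and $M''=M/M'$, and similarly for $N$ and $H$. By \eqref{eq: phases}, $\Hom(M',N'')=0$ and $\Ext^2(M'',N')=0$. Let $F$ be the fibre of $\RHom(M,N)\to\RHom(M',N'')$. Then $H^0F=\Hom(M,N)$ and $H^1F\subseteq\Ext^1(M,N)=0$. There is a triangle
\[
\RHom(M'',N')\to F\to\RHom(M',N')\oplus\RHom(M'',N'').
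\]
Its long exact sequence shows that $\Ext^1(M',N')=\Ext^1(M'',N'')=0$ and that
\[
\hom(M,N)=\hom(M',N')+\hom(M'',N'')+\chi(M'',N').
\]
In particular $H'$ and $H''$ are rigid. Exchange $M$ and $N$ in the last equality and subtract it from $\chi(N,M)$. This gives
\[
\ext^2(N,M)=\ext^2(N',M')+\ext^2(N'',M'')+\chi(N',M'').
\]
Hence $\beta(M,N)=\beta(M',N')+\beta(M'',N'')+\langle M'',N'\rangle$. The result follows by induction on the number of phases.
\end{proof}

\begin{lemma}\label{lem: zero}
Let $H\neq0$ be rigid and semistable of a phase $\varphi$ of dimension zero. Then every stable object $T$ of phase $\varphi$ satisfies $\omega^2T\cong T$. Moreover, there is an integer-valued function $e$ on the semistable objects of phase $\varphi$ such that $\beta(M,N)=e(M)e(N)$.
\end{lemma}

\begin{proof}
The semistable objects of phase $\varphi$ form an $\omega$-stable abelian category of finite length. Its simple objects are the stable ones. By the choice of $\theta$, the class of each of them is a positive multiple of $[H]$. As $\chi(H,H)>0$, any two stable objects satisfy $\chi(T,T')>0$. So $\Hom(T,T')\neq0$ or $\Hom(T',\omega T)\neq0$. Hence the only stable objects are $T$ and $\omega T$, and $\omega^2T\cong T$.

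If $T\cong\omega T$, then $\chi(T,T)>0$ gives $\ext^1(T,T)\leq1$. The category is then uniserial, and an indecomposable object is determined by its length. So $\omega N\cong N$ for all $N$, and we take $e=0$.

If $T\not\cong\omega T$, then $\hom+\ext^2=1$ for each ordered pair of stable objects. So $\ext^1=0$ and the category is semisimple. We take $e(T^{a}\oplus(\omega T)^{b})=a-b$.
\end{proof}

\begin{theorem}\label{thm: exceptional}
Let $E\in D^b(\X)$ be exceptional, with cohomology objects $H^i$. Then there is at most one pair $(i,\varphi)$ such that $H^i_\varphi$ is nonzero and of positive dimension.
\end{theorem}

\begin{proof}
Consider the spectral sequence
\[
E_2^{a,b}=\bigoplus_i\Ext^a(H^i,H^{i+b})\Longrightarrow\Hom(E,E[a+b]).
\]
It is concentrated in $0\leq a\leq2$. The identity of $E$ is detected in $E_2^{0,0}$, so $E_\infty^{0,0}=\kk$ is the only nonzero limit term. Hence all $E_2^{1,b}$ vanish, which says that $\bigoplus_iH^i$ is rigid. Furthermore $\dim E_2^{0,0}-\dim E_2^{2,-1}=1$ and $\dim E_2^{0,1}-\dim E_2^{2,0}=0$. Add these two equalities and apply Lemma \ref{lem: rigid} and \eqref{eq: phases}:
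\[
1=\sum_i\big(\beta(H^i,H^i)+\beta(H^i,H^{i+1})\big)\geq\sum_\varphi\sum_i\big(\beta(H^i_\varphi,H^i_\varphi)+\beta(H^i_\varphi,H^{i+1}_\varphi)\big).
\]
If $\varphi$ has dimension zero, then by Lemma \ref{lem: zero} the inner sum has the form $\sum_i(e_i^2+e_ie_{i+1})=\frac12\sum_i(e_i+e_{i+1})^2\geq0$. If $\varphi$ has positive dimension, then $\omega$ lowers $\varphi$, and so $\beta=\hom$ on semistable objects of phase $\varphi$. The inner sum is then at least the number of $i$ with $H^i_\varphi\neq0$.
\end{proof}

Write $\overline E$ for the image of $E$ in $D^b(\X/\X_0)$, and $\eta E$ for its image in $D^b(\X/\X_1)$. Let $E$ be exceptional. If $r(E)=0$, then Theorem \ref{thm: exceptional} gives $\eta E=0$. If $r(E)\neq0$, then $\overline E$ is a shift of the image of a semistable object of positive rank. We call $E$ \emph{normalized} if this shift is zero.

\begin{lemma}\label{lem: pair}
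Let $(E,F)$ be an exceptional pair of normalized objects with $r(F)<\chi(E,F)\,r(E)$. Then $\Hom(E,F[j])=0$ for $j\neq0$, and $\Hom(E,F)\to\Hom(\eta E,\eta F)$ is injective. Moreover, the fibre of $\Hom(E,F)\otimes E\to F$ is normalized.
\end{lemma}

\begin{proof}
Put $V^j=\Hom(E,F[j])$, and let $G$ be the cone of $\bigoplus_jV^j\otimes E[-j]\to F$. It is exceptional of negative rank, so $\overline G$ is concentrated in one odd degree. We have $H^{j-1}\overline G\cong V^j\otimes\overline E$ for $j\neq0,1$, and an exact sequence
\[
0\to H^{-1}\overline G\to V^0\otimes\overline E\to\overline F\to H^0\overline G\to V^1\otimes\overline E\to0.
\]
So $V^1=0$ and $V^0\otimes\overline E\to\overline F$ is onto. Since $\langle E,F\rangle=\chi(E,F)>0$, the slope of $F$ exceeds that of $E$. Hence $H^{-1}\overline G$ is nonzero, and therefore $V^j=0$ for all $j\neq0$.

The object $H^{-1}\overline G$ is semistable of smaller slope than $E$, so it contains no copy of $\overline E$. Thus each nonzero element of $V^0$ induces a nonzero map $\overline E\to\overline F$. Its image has positive rank because $\overline F$ is semistable.
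\end{proof}

\section{Rationality of Noncommutative del Pezzo Surfaces}

We first reduce the ranks in a full exceptional collection. This step uses only the Euler form.

\begin{proposition}\label{prop: reduction}
There is a full exceptional collection $(L_1,\dots,L_n,Z_1,\dots,Z_m)$ in $D^b(\X)$, with $r(L_i)=1$ and $r(Z_j)=0$, of one of the following two types:
\begin{enumerate}
\item[{\rm(P)}] $n=3$ and $\chi(L_i,L_j)=3(j-i)$ for $i<j$;
\item[{\rm(Q)}] $n=4$ and $\chi(L_i,L_j)=2(j-i)$ for $i<j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Among the full exceptional collections $(L_1,\dots,L_n,Z_1,\dots,Z_m)$ with all $r(Z_j)=0$, choose one for which $(n,\sum_ir(L_i)^2)$ is lexicographically least. An $L_i$ of rank zero could be moved to the right by mutation. So after shifting we have $r_i=r(L_i)>0$. The $r_i$ have no common factor.

Let $N$ be the span of the classes $e_i=[L_i]$. It is defined by the equations $\chi(Z_j,-)=0$, so it contains $p$. The classes $[Z_j]$ are orthonormal for $\chi$. By Lemma \ref{lem: numerics}(4), the form $x\cdot y=-\chi(x,y)$ on
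\[
\Lambda=\big((N\cap\Ker r)/\Z p\big)\otimes\R
\]
therefore has signature $(1,n-3)$. In particular $n\geq3$.

Extend the sequence by $e_{i+n}=s^{-1}e_i$, where $s$ is the operator on $N$ from Section 1. This operator preserves $r$ and acts trivially on $\Lambda$. By rotation, any $n$ consecutive classes come from a minimal collection. Put $a_i=\chi(e_i,e_{i+1})$ and
\[
\lambda_i=e_{i+1}/r_{i+1}-e_i/r_i\in\Lambda\qquad(i\in\Z/n).
\]
Semiorthogonality gives
\begin{equation}\label{eq: toric}
\lambda_{i-1}\cdot\lambda_i=\frac1{r_i^2},\qquad
\lambda_i^2=\frac{a_i}{r_ir_{i+1}}-\frac1{r_i^2}-\frac1{r_{i+1}^2},\qquad
\lambda_i\cdot\lambda_j=0\ \text{ otherwise}.
\end{equation}
It follows that any $n-2$ consecutive $\lambda_i$ form a basis of $\Lambda$: pair a linear relation with the successor of its last term. For $n\geq4$ it also follows that
\[
\Big(\sum_iy_i\lambda_i\Big)^2=\sum_i\frac{a_i}{r_ir_{i+1}}\,y_i^2-\sum_i\frac{(y_i-y_{i-1})^2}{r_i^2}.
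\]
Let $I=\{i\mid a_i>0\}$. Since $\Lambda$ is not negative semidefinite, we obtain for $n\geq4$:
\begin{equation}\label{eq: meets}
\text{any $n-2$ consecutive indices include an element of $I$.}
\end{equation}
The two mutations at position $i$ replace $r_i$ by $|a_ir_{i+1}-r_i|$, or $r_{i+1}$ by $|a_ir_i-r_{i+1}|$. So minimality gives
\begin{equation}\label{eq: minimal}
a_ir_ir_{i+1}\geq2\max(r_i^2,r_{i+1}^2)\qquad(i\in I).
\end{equation}
Thus $\lambda_i^2\geq0$ for $i\in I$, with equality only if $r_i=r_{i+1}$ and $a_i=2$.

\emph{Suppose $n\geq5$.} Let $i\in I$. The space $\lambda_i^\perp$ is negative semidefinite and contains $\lambda_{i+2},\dots,\lambda_{i+n-2}$. Each of these vectors has nonzero product with another of them, so each has negative square. Hence any two distinct elements of $I$ are adjacent. Then $I$ lies in a pair of consecutive indices, contrary to \eqref{eq: meets}.

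\emph{Suppose $n=4$.} By \eqref{eq: meets}, $I$ contains two opposite indices, say $1$ and $3$. The nonzero vectors $\lambda_1$ and $\lambda_3$ are orthogonal and have nonnegative squares, so both are isotropic. Therefore $r_1=r_2$, $r_3=r_4$ and $a_1=a_3=2$. Mutations inside the pairs $(L_1,L_2)$ and $(L_3,L_4)$ preserve all ranks. By Lemma \ref{lem: numerics}(1), they change $a_2=\langle e_2,e_3\rangle$ by $\pm2r_3/r_1$ and by $\pm2r_1/r_3$ respectively, so these numbers are integers. By \eqref{eq: minimal}, the value $a_2=1$ can never be reached. It follows that $r_1=r_3=1$ and that $a_2$ is even. So we can arrange that $a_2=2$.

\emph{Suppose $n=3$.} Since $\Lambda$ is a line, \eqref{eq: toric} gives $\lambda_i^2=r_{i+2}^2/(r_i^2r_{i+1}^2)$. This means that $a_ir_ir_{i+1}=r_1^2+r_2^2+r_3^2$ for each $i$. Let $x\leq y\leq w$ be the three ranks. The integer $(x^2+y^2+w^2)/yw$ exceeds two, so
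\[
3yw\leq x^2+y^2+w^2\leq2y^2+w^2.
\]
Hence $(w-y)(w-2y)\geq0$. By \eqref{eq: minimal} we have $w^2\leq x^2+y^2$, so $w<2y$. Therefore $w=y$, and then $x=y$. So all $r_i=1$ and all $a_i=3$.

In the last two cases $\chi(L_i,L_j)=d(L_j)-d(L_i)=a_i+\dots+a_{j-1}$ for $i<j$, as required.
\end{proof}

Fix any full exceptional collection of type (P) or (Q), and shift the $L_i$ so that they are normalized. By Lemma \ref{lem: pair}, $(L_1,\dots,L_n)$ is strong. Let $\cP$ be the subcategory that it generates. The objects $\eta L_i$ have rank one, so they are simple, and they are isomorphic to each other by Lemma \ref{lem: pair}. Put $D=\End(\eta L_1)$. Any choice of isomorphisms $\eta L_i\cong\eta L_1$ identifies the spaces $\Hom(L_i,L_j)$ with subspaces of $D$.

\begin{lemma}\label{lem: generic}
With this notation:
\begin{enumerate}
\item $\X/\X_1\cong\module D$;
\item for every such choice, the subspaces $\Hom(L_i,L_j)$ generate $D$;
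\item $D$ is not small.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $Y\in D^b(\X)$ has a morphism $Y\to Y'$, with $Y'\in\cP$, whose cone is built from the $Z_j$. Every morphism from $Y$ to $\cP$ factors through it. Since $\eta Z_j=0$, we have $\eta Y\cong\eta Y'$. Write $Y'$ as a bounded complex of sums of the $L_i$. Each $\eta L_i$ is concentrated in degree zero, so the cohomology of $\eta Y'$ is that of the complex obtained by applying $\eta$ term by term, functorially in $Y'$. It is therefore a sum of copies of $\eta L_1$. This proves (1).

Let $D'\subseteq D$ be the division algebra generated by the subspaces in (2). Since $D^b(\X/\X_1)$ is a Verdier quotient of $D^b(\X)$, every element of $D$ has the form $\eta(f)\eta(g)^{-1}$ for morphisms $f,g:Y\to L_1$. We may replace $Y$ by $Y'$. The complex representing $Y'$ and the chain maps representing $f$ and $g$ then have matrices over $D'$. The cohomology of this complex over $D'$ is one-dimensional, so $\eta(f)\eta(g)^{-1}\in D'$. This proves (2).

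The functor $\omega^{-1}$ induces an automorphism $\sigma$ of $D$, and $\eta$ gives a graded homomorphism $\Gamma\to M_{r(\OO)}(D[x;\sigma])$. Its kernel in degree $n$ is $\Hom(\OO,\omega^{-n}T)$, where $T$ is the largest subobject of $\OO$ of rank zero. This grows at most linearly, so the image of $\Gamma$ has quadratic growth. Suppose that $D$ is small. As $D\neq\kk$, it is the function field of a smooth projective curve. Since $\Gamma$ is finitely generated, there is an effective divisor $\Delta$ such that all matrix entries in degree $n\geq1$ have poles bounded by $\Delta+\sigma\Delta+\dots+\sigma^{n-1}\Delta$. Then the image grows linearly, a contradiction.
\end{proof}

\begin{theorem}\label{thm: rational}
Let $\X$ be a noncommutative del Pezzo surface with a full exceptional collection. Then $\X/\X_1\cong\module D$, where $D\cong Q(B)_0$ for a quantum plane $B$. For a collection of type {\rm(P)}, one can choose $B$ so that moreover $\cP\cong D^b(\qgr B)$.
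\end{theorem}

\begin{proof}
By Proposition \ref{prop: reduction} and Lemma \ref{lem: generic}, it remains to identify $D$ in each of the two types. Identify the objects $\eta L_i$ by means of nonzero morphisms $L_i\to L_{i+1}$.

\emph{Type} (P). Put $W_0=\Hom(L_2,L_3)$ and $W_1=\Hom(L_1,L_2)$. Let $G$ be the fibre of $W_0\otimes L_2\to L_3$. It is normalized of rank two, and $(L_1,G)$ is an exceptional pair with $\chi(L_1,G)=3$. By Lemma \ref{lem: pair}, $\Hom(L_1,G[1])=0$. So $W_0W_1$ is the whole six-dimensional space $\Hom(L_1,L_3)$, and $W_0,W_1$ generate $D$. Proposition \ref{prop: plane} now gives $B$. It also shows that $L_1\oplus L_2\oplus L_3$ has the same endomorphism algebra as $\OO\oplus\OO(1)\oplus\OO(2)$ in $\qgr B$. Hence $\cP\cong D^b(\qgr B)$.

\emph{Type} (Q). Write $\Hom(L_1,L_2)=\kk+\kk t$ and $\Hom(L_3,L_4)=\kk+\kk t'$. The space $V=\Hom(L_1,L_4)$ contains $\Hom(L_i,L_j)$ for $i\leq2<j$. Let $L$ be the fibre of $(1,t):L_1^2\to L_2$. Then $\eta L$ is spanned by $(t,-1)^T$, so after a suitable identification $\Hom(L,L_1)=\kk+\kk t$ as well. The same holds for right mutations of $(L_3,L_4)$.

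Mutate the first pair $i$ times to the left and the second pair $j$ times to the right. The outer objects form an exceptional pair of normalized objects of rank one with $\chi=6+2i+2j$. Composing morphisms and using Lemma \ref{lem: pair}, we obtain
\[
\dim\big(\kk[t']_{\leq j}\,V\,\kk[t]_{\leq i}\big)\leq6+2i+2j\qquad(i,j\geq0).
\]
Letting $j$ grow with $i$ fixed shows that $\cB=\kk(t')V\kk[t]$ has left dimension at most two over $\kk(t')$. In particular, $\cB$ is stable under right multiplication by $\kk(t)$. By symmetry it has right dimension at most two over $\kk(t)$. Apply Lemma \ref{lem: generic}(2) to all identifications of $\eta L_1=\eta L_2$ with $\eta L_3=\eta L_4$. This gives the remaining hypothesis of Proposition \ref{prop: ruled}, which completes the proof.
\end{proof}

\begin{example}\label{ex: preprojective}
Let $R$ be a $2$-representation infinite algebra with an acyclic quiver, and suppose that its preprojective algebra $\Pi$ is noetherian. There is an equivalence $D^b(\qgr\Pi)\cong D^b(\module R)$ under which $\OO$ corresponds to $R$ and $(-1)[2]$ corresponds to the Serre functor \cite{Mi,HIO}. The indecomposable projective $R$-modules form a full exceptional collection. Serre vanishing holds because $\Pi$ has finite global dimension and $\Ext^i(\OO,\OO(n))=0$ for $i>0$ and $n\geq0$. The remaining requirements of Definition \ref{def: dP} depend only on the Cartan matrix of $R$. They hold whenever the Euler form of $R$ is isomorphic to that of a commutative del Pezzo surface.
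\end{example}

\section{Noncommutative Quadric Surfaces}

Let $A$ be a noetherian Koszul Artin-Schelter regular algebra with Hilbert series $(1-t)^{-4}$, and let $z\in A_2$ be regular and central. Then $S=A/(z)$ is a Koszul Artin-Schelter Gorenstein algebra of injective dimension three and Gorenstein parameter two. Put $\X=\qgr S$. We assume that $S$ is a noncommutative graded isolated singularity, that is, that $\X$ has finite global dimension.

We recall the following from \cite{SV,HY,MU}. The algebra $C=C_{A^!}(z)_0$ is semisimple of dimension eight, and $\umcm S\cong D^b(\module C)$. Let $r_0,\dots,r_m$ be the dimensions of the simple $C$-modules, so that $\sum_jr_j^2=8$. The $j$-th simple module corresponds to an indecomposable maximal Cohen-Macaulay module $P_j$ with a resolution
\[
0\to A(-1)^{r_j}\to A^{r_j}\to P_j\to0,
\]
which comes from a linear matrix factorization of $z$. Hence its syzygies and cosyzygies $P_j^n=\Omega^{-n}P_j$ fit into exact sequences
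\begin{equation}\label{eq: spinor}
0\to P_j^{n-1}\to\OO(n)^{r_j}\to P_j^n\to0\qquad(n\in\Z).
\end{equation}
By \cite[Appendix A]{dNV}, $D^b(\X)$ has a Serre functor $\omega[2]$, where $\omega$ is the shift $(-2)$ followed by the twist by a graded automorphism of $S$.

The exceptional collection in the next lemma is a case of Orlov's theorem \cite{Or}. We include the verification.

\begin{lemma}\label{lem: quadric}
The collection $(\OO,P_0,\dots,P_m,\OO(1))$ is full and exceptional, the $P_j$ are mutually orthogonal, and $\X$ is a noncommutative del Pezzo surface.
\end{lemma}

\begin{proof}
The resolution of $P_j$ gives $\RHom(\OO,P_j)=\kk^{r_j}$ and $\RHom(\OO(i),P_j)=0$ for $i=1,2$, as well as $\RHom(\OO(3),P_j)=\kk^{r_j}[-2]$. By Serre duality, $\RHom(P_j,\OO)=0$ and $\RHom(P_j,\OO(1))=\kk^{r_j}$. Also $\OO$ is exceptional and $\RHom(\OO(1),\OO)=0$.

Since $P_j$ has depth three and $\Hom(P_i,\OO)=0$, the spaces $\Hom(P_i,P_j)$ and $\Ext^1(P_i,P_j)$ can be computed in $\umcm S$. Moreover $\Ext^2(P_i,P_j)=\Hom(P_j,\omega P_i)^*$ vanishes for degree reasons. So the $P_j$ are exceptional and mutually orthogonal.

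The Betti numbers of $\kk_S$ are $1,4,7,8,8,\dots$, so $\Omega^3\kk$ is a sum of copies of the $P_j^{-3}$. Hence there are exact sequences
\[
0\to P\to\OO(n-2)^7\to\OO(n-1)^4\to\OO(n)\to0
\]
in which $P$ is a sum of copies of the $P_j^{n-3}$. Together with \eqref{eq: spinor}, they show that the collection generates every $\OO(n)$ with $n\geq0$. If a bounded complex $F$ of finitely generated modules is left orthogonal to these objects, then $\RHom_S(F,S)$ has finite dimensional cohomology. By biduality $F=0$ in $D^b(\X)$. So the collection is full.

Conditions (1) and (2) of Definition \ref{def: dP} hold because $S$ is Gorenstein and generated in degree one, with $\dim S_n=(n+1)^2$. For (3), split $K\otimes\R$ into the subspace $\{\sum_jx_j[P_j]\mid\sum_jx_jr_j=0\}$ and the span of $[\OO]$, $\sum_jr_j[P_j]$ and $[\OO(1)]$. The two summands are orthogonal on both sides. On the first, $\chi$ is symmetric and positive definite. On the second its Gram matrix is
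\[
\begin{pmatrix}1&8&4\\0&8&8\\0&0&1\end{pmatrix},
\]
whatever $S$ is. So (3) holds for $S$ because it holds for the commutative quadric $\PP^1\times\PP^1$.
\end{proof}

\begin{theorem}\label{thm: quadric}
The algebra $S$ is prime, and there is a quantum plane $B$ such that one of the following holds.
\begin{enumerate}
\item $C\cong M_2(\kk)\times M_2(\kk)$. Then $S$ is a domain, $Q(S)_0\cong Q(B)_0$, and the four objects in Lemma \ref{lem: quadric} have rank one.
\item $C\cong M_2(\kk)\times\kk^4$ or $C\cong\kk^8$. Then $Q(S)_0\cong M_2(Q(B)_0)$. Number the simple $C$-modules so that $r_0=1$. There is a semiorthogonal decomposition
\[
D^b(\qgr S)=\langle D^b(\qgr B),Z_1,\dots,Z_m\rangle,
\]
where the $Z_j$ are mutually orthogonal exceptional objects with $r(Z_j)=0$ and $d(Z_j)=r_j$.
\end{enumerate}
\end{theorem}

\begin{proof}
The three listed algebras are the only semisimple algebras of dimension eight. By the formula for the Hilbert polynomial in the proof of Lemma \ref{lem: numerics}, the objects of $\X_1$ come from the modules of Gelfand-Kirillov dimension at most two.

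We first show that $\OO$ has no nonzero subobject in $\X_1$. Otherwise, by Theorem \ref{thm: exceptional}, its Harder-Narasimhan factor of greatest phase has dimension zero. By Lemmas \ref{lem: rigid} and \ref{lem: zero}, there is then a nonzero $T\subseteq\OO$ in $\X_0$ with $\omega^2T\cong T$. Ampleness gives $\Hom(\OO,T)\neq0$, which contradicts $\End(\OO)=\kk$.

Now let $I\neq0$ be a graded ideal of $S$, and let $x$ be homogeneous with $Ix=0$. The ideal $I$ has positive rank, so by Theorem \ref{thm: rational} the object $\eta\OO$ embeds in a finite sum of copies of $\eta I$. Hence some graded right ideal $J$ with $r(S/J)=0$ embeds in a finite sum of copies of $I$. Then $Jx=0$, so $Sx$ has Gelfand-Kirillov dimension at most two. As $S$ is left noetherian, $SxS$ is a finite sum of homomorphic images of $Sx$. So $SxS$ has rank zero, and $x=0$. Thus $S$ is prime. The modules of rank zero are then the Goldie torsion modules, and Theorem \ref{thm: rational} gives
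\[
Q(S)_0=\End(\eta\OO)\cong M_{r(\OO)}(Q(B)_0).
\]

The rank is proportional to the multiplicity, and $S$ and $P_j$ have multiplicities $2$ and $r_j$. Since $r(K)=\Z$, we get $r(\OO)=1$ if all $r_j=2$, and $r(\OO)=2$ otherwise. In the first case every nonzero morphism $\OO\to\OO(n)$ is injective, so $S$ is a domain. This proves (1).

For (2), add a multiple of $r$ to $d$ so that $d(\OO)=0$. Then $(r,d)$ takes the value $(2,2n)$ on $\OO(n)$ and the value $r_j(1,\frac12)$ on $P_j$. Rotate to obtain the collection $(P_0,P_1,\dots,P_m,\OO(1),\OO(2))$. We perform three steps and record the vectors $(r,d)$, up to sign, with $j$ running over $1,\dots,m$. First mutate $P_1,\dots,P_m$ to the right end:
\[
(1,\tfrac12),\quad(2,2),\quad(2,4),\quad r_j(1,\tfrac52).
\]
Next mutate $\OO(1)$ to the left of $P_0$, and rotate:
\[
(1,\tfrac12),\quad(2,4),\quad r_j(1,\tfrac52),\quad(1,\tfrac72).
\]
Finally mutate all the inner objects past the last one:
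\[
(1,\tfrac12),\quad(1,\tfrac72),\quad(1,\tfrac{13}2),\quad(0,r_j).
\]
This collection has type (P). Its last $m$ objects are mutually orthogonal, because the same mutations were applied to each of $P_1,\dots,P_m$. Theorem \ref{thm: rational} completes the proof.
\end{proof}

In case (2) we have $\chi(x,Z_j)=r_j\,r(x)$ for $x\in K_0(\qgr B)$, so the projection of $Z_j$ to the quantum plane has the class $r_jp$ of $r_j$ points. The decomposition therefore has the numerical shape of a blow-up of the plane. For $C\cong\kk^8$ the centers are seven points. For $C\cong M_2(\kk)\times\kk^4$ they are three points and a fat point of multiplicity two, of the kind considered in \cite{BePr}.

\begin{example}
All three algebras $C$ occur. The commutative smooth quadric has $C\cong M_2(\kk)\times M_2(\kk)$. For $A=\kk_{-1}[x_1,\dots,x_4]$ and $z=\sum_ix_i^2$, the Clifford deformation is the group algebra of $(\Z/2)^4$, so $C\cong\kk^8$. Finally, \cite[Section 5]{LSW} gives a double Ore extension $A$ of $\kk_{-1}[x_1,x_2]$, of class $\mathbb T$, for which $z=x_1^2+x_2^2+y_1^2+y_2^2$ has $C\cong M_2(\kk)\times\kk^4$. By Theorem \ref{thm: quadric}, that quadric is prime, is not a domain, and is birational to a quantum plane up to Morita equivalence.
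\end{example}

\end{document}
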